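\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\par\noindent{\bf Proof}\\}{\hfill$\square$\par\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\nv}{\nabla^{\rm v}}
\newcommand{\nh}{\nabla^{\rm h}}

\begin{document}

\title{Uniqueness in the Calder\'on Problem With Data on Opposite Ends of a Cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We study the Calder\'on problem at one frequency on a cylinder $[0,1]\times N$ of dimension $n\geq 3$, with $N$ closed, when the Dirichlet data are prescribed on one end and the Neumann data are read on the other. Daud\'e, Kamran and Nicoleau showed that uniqueness fails for certain operators with separated variables. We consider arbitrary smooth magnetic Schr\"odinger operators whose metric is conformal to a product. If the cross-section is Anosov, we prove that the data determine the operator up to gauge unless its variables separate in some layer $I\times N$. This gives global uniqueness for generic smooth coefficients. If the coefficients are analytic in the axial variable, we find all smooth operators of this kind with the same data: apart from gauge, the only ambiguity is a one-dimensional isospectral deformation of a separable potential. Without a magnetic potential the same results hold when the cross-section is nonpositively curved or is any Riemannian product.

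\section{Introduction}
Let $N$ be a closed connected manifold of dimension $n-1\geq 2$. We write $(z,x)$ for points of the cylinder $M=[0,1]\times N$, and $\Gamma_0=\{z=0\}$, $\Gamma_1=\{z=1\}$ for its ends. By a \emph{triple} $(G,A,q)$ we mean a metric
\[G=c^{4/(n-2)}(dz^2+g),\qquad c\in C^\infty(M),\quad c>0,\]
where $g$ is a smooth metric on $N$, together with a smooth real 1-form $A$ and a smooth real function $q$ on $M$. The triple defines the magnetic Schr\"odinger operator $H=d_A^*d_A+q$, where $d_A=d+iA$ and the adjoint is taken with respect to $G$. A fixed real frequency can be absorbed in $q$. The \emph{transmission data} of the triple are
\[\cC=\big\{\big(u|_{\Gamma_1},\ \partial_\nu u\,dS_G|_{\Gamma_0}\big)\ :\ u\in H^1(M),\ Hu=0,\ u|_{\Gamma_0}=0\big\}.\]
If $0$ is not a Dirichlet eigenvalue, this is the graph of the block of the Dirichlet to Neumann (DN) map that goes from $\Gamma_1$ to $\Gamma_0$. We make no spectral assumption, and we ask what $\cC$ says about $(G,A,q)$.

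When sources and measurements share a piece of the boundary, the smooth problem is now well understood. After the Euclidean results of \cite{SU,NSU} and the results of \cite{DKSaU,DKLS} in conformally product geometries, uniqueness for general smooth metrics from one boundary patch was obtained in \cite{OA}. It was extended to magnetic and electric potentials by C\^arstea--Feizmohammadi--Krupchyk--Uhlmann \cite{CFKU}. That proof begins by determining the coefficients at the patch from the singularity of the DN map. The transmission block has a smooth kernel, so this first step is not available to us.

Much less is known for disjoint sets. The Carleman estimate method of \cite{BU,KSU,DKSjU,KS} uses front and back faces whose closures meet. There is a two-dimensional theorem for interlaced arcs \cite{IUY}, and there are results that use all frequencies \cite{LO}. In an infinite Euclidean slab, data on opposite hyperplanes determine compactly supported coefficients \cite{LU,KLU}. For two-ended compact cylinders the known results are negative. Daud\'e--Kamran--Nicoleau observed that on a warped product the transmission data see a potential depending on $z$ only through the Dirichlet spectrum of a one-dimensional operator. This produces infinite-dimensional families of counterexamples, first for toric cylinders \cite{DKN1} and then for general closed cross-sections \cite{DKN2}; see also the survey \cite{DKN3}.

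These examples leave open whether the failure comes from the position of the measurements or from the separation of variables. We show, for large classes of cross-sections, that it comes from the latter. We know of no earlier uniqueness theorem at one frequency for general smooth coefficients on a compact manifold of dimension $n\geq3$ in which the Dirichlet and Neumann sets are a positive distance apart.

To state the results, define the \emph{effective potential} of a triple by
\begin{equation}\label{Q}
Q=c^{4/(n-2)}q+c^{-1}(\partial_z^2+\Delta_g)c .
\end{equation}
For a fixed metric, knowing $Q$ is the same as knowing $q$. We say that the triple \emph{separates} on a nonempty open interval $I\subset(0,1)$ if
\[\iota_{\partial_z}dA=0\quad\mbox{and}\quad Q(z,x)=p(x)+b(z)\qquad\mbox{on } I\times N\]
for some functions $p$ and $b$. We compare two triples $(G_j,A_j,q_j)$, $j=1,2$, under the following hypothesis.
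\begin{itemize}
\item[(H)] Either the geodesic flow of $(N,g_1)$ is Anosov; or $A_1=A_2=0$, and $(N,g_1)$ has nonpositive sectional curvature or is a Riemannian product of two manifolds of positive dimension.
\end{itemize}
The first alternative includes all negatively curved cross-sections. The second includes the flat tori of \cite{DKN1}.

The paper has three parts. Part I constructs complex geometric optics (CGO) solutions that vanish on one end. Every geodesic of $N$ is trapped, so we do not concentrate the solutions along a geodesic segment. We localize them instead in a Gaussian spectral window of $\sqrt{-\Delta_g}$. Identities between such solutions become boundary value problems for a complex transport equation on the sphere bundle of $N$, and (H) makes these problems rigid.

In part II we recover the principal and first order terms. These admit no exceptional case.

\begin{theorem}\label{thm1}
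If $\cC_1=\cC_2$, then $g_1=g_2$. If also {\rm (H)} holds, there are a constant $\kappa>0$ and a real $\chi\in C^\infty(M)$ such that
\begin{equation}\label{gauge}
g_1=g_2,\qquad A_2-A_1=d\chi,\qquad e^{i\chi}|_{\partial M}=1,\qquad \frac{c_2}{c_1}\Big|_{\Gamma_0}=\frac1\kappa,\qquad \frac{c_2}{c_1}\Big|_{\Gamma_1}=\kappa .
\end{equation}
\end{theorem}

In part III we turn to the electric potential. At leading order the CGO solutions determine it up to a function of $z$, and the examples of \cite{DKN1,DKN2} show that such a function can really occur. We cancel it exactly with a one-dimensional transformation operator. What remains is a commutator which measures the failure of separation.

\begin{theorem}\label{thm2}
Assume {\rm (H)} and $\cC_1=\cC_2$. Then $Q_2-Q_1=V'(z)$ for some $V\in C^\infty([0,1])$ with $V(0)=V(1)=0$. Both triples separate on every open interval on which $V$ has no zero.
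\end{theorem}

This leads to the main result, in which the second triple is only assumed to be smooth.

\begin{theorem}\label{thm3}
Assume {\rm (H)}.
\begin{itemize}
\item[(i)] Suppose that the first triple separates on no interval, or that $Q_1=Q_2$ along some curve joining $\Gamma_0$ to $\Gamma_1$. Then $\cC_1=\cC_2$ if and only if \eqref{gauge} holds for some $\kappa,\chi$ and $Q_1=Q_2$.
\item[(ii)] Suppose that the first triple separates on $(0,1)$, with $Q_1=p(x)+b_1(z)$. Then $\cC_1=\cC_2$ if and only if \eqref{gauge} holds for some $\kappa,\chi$ and $Q_2=p(x)+b_2(z)$, where $-\partial_z^2+b_1$ and $-\partial_z^2+b_2$ have the same Dirichlet spectrum on $[0,1]$.
\end{itemize}
If $Q_1$ and $\iota_{\partial_z}dA_1$ are real analytic in $z\in(0,1)$ for each $x$, then one of these two cases occurs.
\end{theorem}

For the anisotropic Calder\'on problem at a fixed frequency we obtain the following.

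\begin{corollary}\label{cor}
Let $A_j=0$ and $q_j=-\lambda$ with $\lambda\in\R$, and assume {\rm (H)}. Suppose that the first triple separates on no interval; this holds for a dense $G_\delta$ set of positive $c_1\in C^\infty(M)$. Then $\cC_1=\cC_2$ if and only if $G_2=h^{4/(n-2)}G_1$, where $h>0$ and, for some $\kappa>0$,
\begin{equation}\label{yamabe}
\Delta_{G_1}h+\lambda\big(h-h^{\frac{n+2}{n-2}}\big)=0,\qquad h|_{\Gamma_0}=\kappa^{-1},\qquad h|_{\Gamma_1}=\kappa .
\end{equation}
In particular, if $\cC_1=\cC_2$, $\lambda\geq0$ and the metrics agree at one boundary point, then $G_1=G_2$.
\end{corollary}
The equation in \eqref{yamabe} is the gauge equation found in \cite{DKN2}.

Two cases are not settled here. If a smooth triple separates on some interval but not on all of $(0,1)$, Theorem \ref{thm2} confines the ambiguity to the separating layers, but we do not decide whether it occurs. Our method also does not cover the round sphere as a cross-section; see Remark \ref{sphere}.

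Several of the tools come from earlier work. Pseudodifferential amplitudes were used to remove a magnetic term in \cite{NSU}. Convexified weights and CGO solutions vanishing on part of the boundary appear in \cite{KSU}, and inversion mode by mode on a cylinder appears in \cite{KSaU}. The use of a holomorphic logarithm to recover the magnetic potential follows \cite{DKSjU}. Our induction on moments in $z$ is the counterpart of differentiating an attenuated ray transform at zero attenuation, as in \cite{KS,DKLS}.

\section*{PART I - CGO Solutions on a Cylinder With Closed Cross-Section}

\section{A Complex Transport Equation}
Fix a metric $g$ on $N$. We identify the unit tangent and cotangent bundles and denote both by $SN$. Let $\varphi_t$ be the geodesic flow and $X$ its generator. A function on $SN$ is called \emph{basic} if it depends on the base point only. A 1-form $\omega$ on $N$ is regarded as the function $(x,\theta)\mapsto\omega_x(\theta)$, so that $Xf=d_Nf$ for basic $f$. This section studies the operator
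\[D=\partial_z+iX .\]
If $Dw=0$ and $\rho\in SN$, then $w(z,\varphi_t\rho)$ is holomorphic in $\zeta=z+it$. The reflection principle therefore gives, for $w\in C^\infty([0,1]\times SN)$,
\begin{equation}\label{reflection}
Dw=0,\quad w(0)=0\qquad\Longrightarrow\qquad w=0 .
\end{equation}
Here and below $w(z)$ means $w(z,\cdot)$. Put $\gamma(\zeta)=e^{\zeta^2/4}$, so that $|\gamma(z+it)|=e^{(z^2-t^2)/4}$.

\begin{lemma}\label{cauchy}
{\rm (i)} For $F\in C_c^\infty(\R\times SN)$ there is $w\in C^\infty(\R\times SN)$ with $Dw=F$.

\noindent{\rm (ii)} Let $F\in C^\infty([0,1]\times SN)$ and $F_0,F_1\in C^\infty(SN)$. Suppose that for all $\rho\in SN$
\begin{equation}\label{moment}
\int_\R\Big(\int_0^1F(z,\varphi_t\rho)\gamma(z+it)\,dz-F_1(\varphi_t\rho)\gamma(1+it)+F_0(\varphi_t\rho)\gamma(it)\Big)dt=0 .
\end{equation}
Then there is $w\in C^\infty([0,1]\times SN)$ with $Dw=F$, $w(0)=F_0$ and $w(1)=F_1$.
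\end{lemma}
\begin{proof}
Let $F$ have compact support in $z$ and belong to $L^\infty(\R;C^m(SN))$ for every $m$. Define
\begin{equation}\label{cauchyint}
w(z_0,\rho)=\frac1{2\pi}\int_{\R^2}\frac{\gamma(z_0-\zeta)}{z_0-\zeta}\,F(z,\varphi_t\rho)\,dz\,dt,\qquad \zeta=z+it .
\end{equation}
Since $SN$ is compact, $\|f\circ\varphi_t\|_{C^m}\leq C_me^{C_m|t|}\|f\|_{C^m}$. The function $e^{C_m|t|}\gamma(\zeta)/\zeta$ is integrable on each vertical strip. Continuity of translations in $L^1$ then shows that $w\in C(\R;C^m(SN))$ for every $m$. As $\gamma(\zeta)/(2\pi\zeta)$ is a fundamental solution of $\partial_z+i\partial_t$, we have $\partial_zw=F-iXw$. Iterating this equation shows that $w$ is smooth on $J\times SN$ for every closed interval $J$ over which $F$ is smooth. This proves (i).

For (ii), subtract $(1-z)F_0+zF_1$ from the unknown $w$. An integration by parts shows that \eqref{moment} is preserved, so we may assume $F_0=F_1=0$. Fix $\rho$ and consider the entire function
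\[\Theta(\mu)=\int_\R\int_0^1F(z,\varphi_t\rho)\gamma(\zeta)e^{\mu\zeta}\,dz\,dt .\]
Condition \eqref{moment} at the point $\varphi_s\rho$ says that $\Theta(-is/2)=0$, because $\gamma(\zeta-is)=\gamma(\zeta)e^{-is\zeta/2}e^{-s^2/4}$. Hence $\Theta\equiv0$. Extend $F$ by zero and define $w$ by \eqref{cauchyint}. For $z_0>1$ and $0\leq z\leq1$,
\[\frac{\gamma(z_0-\zeta)}{z_0-\zeta}=\gamma(z_0)\int_0^\infty e^{-sz_0}\gamma(\zeta)e^{(s-z_0/2)\zeta}\,ds ,\]
so $w(z_0)=0$ by Fubini's theorem. For $z_0<0$ the same formula holds with $-\int_{-\infty}^0$ in place of $\int_0^\infty$. By continuity, $w(0)=w(1)=0$.
\end{proof}

The next proposition is the only place where the geometry of $N$ enters.

\begin{proposition}\label{rigid}
Let $w\in C^\infty([0,1]\times SN)$, with $w(0)$ and $w(1)$ basic, satisfy
\[Dw=f+\omega ,\]
where $f\in C^\infty(M)$ and $\omega(z)$ is a smooth family of 1-forms on $N$, all complex valued. Assume that $g$ is Anosov, or that $\omega=0$ and $g$ is nonpositively curved or a product. Then $w(z)$ is basic for all $z$, and
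\[\partial_zw=f,\qquad i\,d_Nw=\omega .\]
\end{proposition}
\begin{proof}
Once $w$ is basic, the two equations are the even and odd parts in $\theta$ of $Dw=f+\omega$. Set $w_k=\int_0^1z^kw\,dz$ for $k\geq0$, and $w_{-1}=0$. Integration by parts gives
\begin{equation}\label{recursion}
iXw_k=kw_{k-1}+f_k+\omega_k,\qquad \omega_k=\int_0^1z^k\omega\,dz,
\end{equation}
where $f_k$ is basic and includes the boundary terms. If all $w_k$ are basic, then $w(z,x,\theta)-w(z,x,\theta')$ is orthogonal to all polynomials in $z$, and so $w$ is basic.

\emph{Anosov case.} We use the theorem of Dairbekov and Sharafutdinov \cite{DS}: on a closed Anosov manifold, a smooth function with zero integral over every closed geodesic vanishes, and a smooth 1-form with this property is exact. Suppose that $w_{k-1}$ is basic. Then $iXw_k=\tilde f+\omega_k$ with $\tilde f$ basic. Integrating over each closed geodesic in both directions shows that $\tilde f$ and $\omega_k$ separately have zero integrals. Hence $\tilde f=0$ and $\omega_k=d_N\eta$ for some $\eta\in C^\infty(N)$. The function $iw_k-\eta$ is invariant under the flow, so it is constant by ergodicity. Thus $w_k$ is basic, and induction applies.

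\emph{Nonpositive curvature.} Let $\nv,\nh$ be the vertical and horizontal gradients on $SN$, and $-\mathrm{div}^{\rm v},-\mathrm{div}^{\rm h}$ their adjoints. We use the commutator formulas and the Pestov identity \cite[Lemma 2.1, Proposition 2.2]{PSU}:
\begin{gather*}
[X,\nv]=-\nh,\qquad \mathrm{div}^{\rm h}\nv-\mathrm{div}^{\rm v}\nh=(n-2)X,\\
\|\nv Xu\|^2=\|X\nv u\|^2-(R\nv u,\nv u)+(n-2)\|Xu\|^2 .
\end{gather*}
Here $X$ is skew-adjoint and the curvature operator $R$ is nonpositive. Suppose that $w_{k-1}$ is basic. By \eqref{recursion}, $\nv Xw_k=0$. The Pestov identity gives $Xw_k=0$ and $X\nv w_k=0$. The commutator formulas then give $\nh w_k=0$ and $\mathrm{div}^{\rm h}\nv w_k=0$. Using \eqref{recursion} for $k+1$,
\[(k+1)\|\nv w_k\|^2=i(\nv Xw_{k+1},\nv w_k)=i(X\nv w_{k+1}+\nh w_{k+1},\nv w_k)=0 .\]
The fibres of $SN$ are connected, so $w_k$ is basic, and induction applies again.

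\emph{Products.} Let $N=N_1\times N_2$, and let $X_1,X_2$ be the geodesic fields of the factors, acting on $SN_1\times SN_2$. For each angle $\vartheta$, the map $(\theta_1,\theta_2)\mapsto\theta_1\cos\vartheta+\theta_2\sin\vartheta$ into $SN$ carries $X_1\cos\vartheta+X_2\sin\vartheta$ to $X$. The pullbacks of the basic functions $f(z),w(0),w(1)$ do not depend on $\vartheta$. By the spectral theorem, $L^2(SN_1\times SN_2)$ can be identified with a space $L^2(\Omega)$ on which $iX_1,iX_2$ are multiplication by real functions $s_1,s_2$. Integrating the pulled back equation in $z$, we find at almost every point of $\Omega$ that
\[e^{\mu}w(1)-w(0)-\int_0^1e^{\mu z}f(z)\,dz=0\qquad\mbox{for }\mu=s_1\cos\vartheta+s_2\sin\vartheta,\quad\vartheta\in\mathbb{Q}.\]
Where $(s_1,s_2)\neq0$ these values of $\mu$ accumulate, so the identity holds for all $\mu\in\C$. At such points the measure $w(1)\delta_1-w(0)\delta_0-f\,dz$ is zero. Consequently $w(0)$ and $f(z)$ are annihilated by $X_1$ and $X_2$, so they are constant on $N$. Now \eqref{reflection} gives $w=w(0)+\int_0^zf$.
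\end{proof}

\begin{remark}\label{sphere}\rm
Some assumption on $g$ is needed in Proposition \ref{rigid}. On the round unit sphere a coordinate function satisfies $X^2x_1=-x_1$. For $\eta\in C_c^\infty((0,1))$, the function $w=\eta'x_1-i\eta Xx_1$ vanishes at both ends and solves $Dw=(\eta''-\eta)x_1$.
\end{remark}

\section{Pseudodifferential Operators in a Spectral Window}
The purpose of this section is to pass from operator identities to the transport equation. From now on $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(N,g)$, and $K=\sqrt{-\Delta_g}$. We denote by $\Psi^m$ the classical pseudodifferential operators of order $m$ on $N$, and by $\sigma(T)$ the principal symbol of $T$, usually restricted to $SN$.

We use the following standard facts \cite{Ta}. The operator $K$ belongs to $\Psi^1$ and has principal symbol $|\xi|_g$. There is a continuous linear map $\Op:C^\infty(SN)\to\Psi^0$ with $\sigma(\Op(b))=b$. For $T\in\Psi^0$, Egorov's theorem says that $e^{itK}Te^{-itK}\in\Psi^0$, with symbol $\sigma(T)\circ\varphi_t$.

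We also need coherent states. Given $(x_0,\xi_0)$ with $\xi_0\neq0$, set in a chart
\[f_\epsilon(x)=\epsilon^{-(n-1)/4}\eta(x)\exp\big((i\xi_0\cdot(x-x_0)-|x-x_0|^2)/\epsilon\big),\]
where $\eta$ is a cutoff equal to $1$ near $x_0$. As $\epsilon\to0$, $f_\epsilon$ tends weakly to zero, $\|f_\epsilon\|$ has a positive limit, and
\begin{equation}\label{coherent}
\|(T-\sigma(T)(x_0,\xi_0))f_\epsilon\|\to0\quad(T\in\Psi^0),\qquad \|(\epsilon K-|\xi_0|_g)f_\epsilon\|=O(\epsilon^{1/2}).
\end{equation}
The last bound follows by computing $(-\epsilon^2\Delta_g-|\xi_0|_g^2)f_\epsilon$ and dividing by $\epsilon K+|\xi_0|_g$. The same $f_\epsilon$ serves for every metric $g$.

For $\tau,z\in\R$ define the self-adjoint smoothing operator
\[E_\tau(z)=\exp\big(z(K-\tau)-(K-\tau)^2\big).\]
For $z$ in a bounded set and $j\geq0$, the spectral theorem gives
\begin{equation}\label{window}
\|(K-\tau)^jE_\tau(z)\|\leq C_j,\qquad \int_\R\|E_\tau(0)f\|^2d\tau=\sqrt{\pi/2}\,\|f\|^2 .
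\end{equation}

\begin{proposition}\label{symbol}
Let $T(z)$, $0\leq z\leq1$, be a smooth family in $\Psi^0$, let $T_0,T_1\in\Psi^0$, and put
\[Y_\tau=\int_0^1E_\tau(-z)T(z)E_\tau(z)\,dz-E_\tau(-1)T_1E_\tau(1)+E_\tau(0)T_0E_\tau(0).\]
If $\|Y_\tau\|\to0$ as $\tau\to+\infty$, then there is $w\in C^\infty([0,1]\times SN)$ with
\[Dw=\sigma(T(z)),\qquad w(0)=\sigma(T_0),\qquad w(1)=\sigma(T_1).\]
\end{proposition}
\begin{proof}
The operators $Y_\tau$ are uniformly bounded for $\tau\in\R$. By \eqref{window} and the Cauchy--Schwarz inequality, the integral
\[Y=\int_\R E_\tau(0)Y_\tau E_\tau(0)\,d\tau\]
converges weakly, and its part over $\tau>\tau_0$ has norm at most $C\sup_{\tau>\tau_0}\|Y_\tau\|$. The part over $\tau\leq\tau_0$ is a norm convergent integral of compact operators, since $\|E_\tau(0)\|\leq e^{-\tau^2}$ for $\tau\leq0$. Thus $Y$ is compact.

Let $e,e'$ be eigenfunctions of $K$ with eigenvalues $\mu,\mu'$, and put $\delta=\mu-\mu'$. In $(Ye',e)$ the matrix element $(T(z)e',e)$ is multiplied by
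\[e^{-z\delta}\int_\R e^{-2(\mu-\tau)^2-2(\mu'-\tau)^2}d\tau=\frac{\sqrt\pi}{2}e^{-z\delta-\delta^2}=\frac14\int_\R\gamma(z+it)e^{it\delta}\,dt .\]
The two boundary terms behave in the same way. It follows that
\[4Y=\int_\R e^{itK}\Big(\int_0^1\gamma(z+it)T(z)\,dz-\gamma(1+it)T_1+\gamma(it)T_0\Big)e^{-itK}dt .\]
Take coherent states at $\rho\in SN$. Compactness gives $(Yf_\epsilon,f_\epsilon)\to0$. We compute the same limit using Egorov's theorem and \eqref{coherent} for each fixed $t$, followed by dominated convergence. The result is \eqref{moment} for the three symbols, and Lemma \ref{cauchy}(ii) applies.
\end{proof}

\section{CGO Solutions Vanishing on One End}
In this section we construct the solutions for operators of the form
\begin{equation}\label{normal}
P=-\partial_z^2+L(z),\qquad L(z)=d_{a(z)}^*d_{a(z)}+Q(z)=K^2-2i\langle a(z),d_N\,\cdot\,\rangle+\ell(z).
\end{equation}
Here $a(z)$ is a smooth family of real 1-forms on $N$, $Q$ is smooth and real, and $\ell=i\,d_N^*a+|a|^2+Q$. A prime denotes $\partial_z$. We extend $a$ and $Q$ to real smooth families with compact support in $z\in\R$. By Lemma \ref{cauchy}(i) we can fix a smooth $\psi$ with $D\psi=a$. Set
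\[B^+(z)=\Op\big(e^{\psi(z)}\big),\qquad B^-(z)=\Op\big(e^{-\overline{\psi(z)}}\big).\]
We write
\[\cX=C([0,1];H^1(N))\cap C^1([0,1];L^2(N)),\qquad \|f\|_\tau=\|f\|+\tau^{-1}\|Kf\| .\]

\begin{proposition}\label{cgo}
For $\tau\geq1$ and $f,\tilde f$ in the unit ball of $L^2(N)$ there are $u,v\in\cX$ with $Pu=Pv=0$, $u(0)=0$, $v(1)=0$ and
\begin{align*}
u(z)&=e^{\tau z}\big(B^+(z)E_\tau(z)f+r^+(z)\big),&\|r^+(z)\|_\tau&\leq C(\tau^{-1}+e^{-2\tau z}),\\
v(z)&=e^{-\tau z}\big(B^-(z)E_\tau(-z)\tilde f+r^-(z)\big),&\|r^-(z)\|_\tau&\leq C(\tau^{-1}+e^{-2\tau(1-z)}).
\end{align*}
Moreover, in $L^2(N)$,
\[u'(0)=2\tau\big(B^+(0)E_\tau(0)f+O(\tau^{-1})\big),\qquad v'(1)=-2\tau e^{-\tau}\big(B^-(1)E_\tau(-1)\tilde f+O(\tau^{-1})\big).\]
All constants are independent of $\tau,z,f,\tilde f$.
\end{proposition}

\subsection{A Right Inverse With Bounds on Every Slice}
We need to control the remainders on each slice $\{z\}\times N$ without the loss of a trace theorem. An explicit right inverse provides this.

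\begin{lemma}\label{inverse}
For $\tau\geq1$ and $F\in L^2(M)$ there is $y\in\cX$ with $Py=F$, $y(0)=0$ and
\[\sup_{0\leq z\leq1}e^{-\tau z}\big(\|(\tau+K)y(z)\|+\|y'(z)\|\big)\leq C\|e^{-\tau z}F\|_{L^2(M)},\]
where $C$ depends only on $P$.
\end{lemma}
\begin{proof}
Let $\Phi(z)=\tau z+mz^2/2$, with $m\geq1$ to be chosen. First consider the scalar equation $-y''+\mu^2y=F$, where $\mu\geq0$. Let $z_\mu$ be the point of $[0,1]$ at which the concave function $\mu z-\Phi(z)$ is largest. A solution with $y(0)=0$ is given by
\[y_1(z)=-\int_{z_\mu}^ze^{\mu(z-s)}F(s)\,ds,\qquad y(z)=\int_0^ze^{-\mu(z-s)}y_1(s)\,ds .\]
For $s$ between $z_\mu$ and $z$ we have $(\mu-\Phi'(s))(z-s)\leq0$, and therefore
\[\mu(z-s)-\Phi(z)+\Phi(s)\leq-m(z-s)^2/2 .\]
The Cauchy--Schwarz inequality gives $\sup e^{-\Phi}|y_1|\leq m^{-1/4}\|e^{-\Phi}F\|_{L^2(0,1)}$. Since $\Phi'\geq\tau$, the quantity $(\tau+\mu)\sup e^{-\Phi}|y|$ obeys the same bound. Since $y'=y_1-\mu y$, the quantity $\sup e^{-\Phi}|y'|$ obeys twice that bound.

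Expanding in eigenfunctions of $K$ and summing squares, we obtain a right inverse $\mathcal G:L^2(M)\to\cX$ of $-\partial_z^2+K^2$ with $(\mathcal GF)(0)=0$ and
\[\sup_ze^{-\Phi}\big(\|(\tau+K)\mathcal GF\|+\|(\mathcal GF)'\|\big)\leq3m^{-1/4}\|e^{-\Phi}F\|_{L^2(M)} .\]
Now $P\mathcal G=1+(L-K^2)\mathcal G$ and $\|(L(z)-K^2)f\|\leq C_0\|(1+K)f\|$. Fix $m$ so that $3C_0m^{-1/4}\leq1/2$. Then $P\mathcal G$ has an inverse of norm at most $2$ on $e^\Phi L^2(M)$, and we take $y=\mathcal G(P\mathcal G)^{-1}F$. The estimate follows because $m$ does not depend on $\tau$.
\end{proof}

\subsection{Proof of Proposition \ref{cgo}}
Put $U^+(z)=e^{\tau z}B^+(z)E_\tau(z)f$ and $U^-(z)=e^{-\tau z}B^-(z)E_\tau(-z)\tilde f$. Differentiating $e^{\pm\tau z}E_\tau(\pm z)$ in $z$ multiplies it by $\pm K$. Hence $PU^\pm$ is obtained from $U^\pm$ by replacing $B^\pm$ with
\[-(B^\pm)''\mp2(B^\pm)'K+[K^2,B^\pm]+(L-K^2)B^\pm .\]
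This is a smooth family in $\Psi^1$. With $b^\pm=\sigma(B^\pm)$, its principal symbol on $SN$ is
\[\mp2\partial_zb^\pm-2iXb^\pm+2ab^\pm .\]
This vanishes because $D\psi=a$ and $a$ is real, so the family lies in $\Psi^0$. By \eqref{window},
\begin{equation}\label{approx}
\|PU^\pm(z)\|+\|U^\pm(z)\|_\tau\leq Ce^{\pm\tau z},\qquad -1\leq z\leq2 .
\end{equation}

We impose the boundary condition by reflection. For $u_0(z)=U^+(z)-U^+(-z)$ we have
\[Pu_0(z)=(PU^+)(z)-(PU^+)(-z)-(L(z)-L(-z))U^+(-z).\]
The operator $L(z)-L(-z)$ has order one and coefficients of size $O(z)$. By \eqref{approx},
\[\|Pu_0(z)\|\leq C\big(e^{\tau z}+(1+\tau z)e^{-\tau z}\big)\leq Ce^{\tau z},\qquad0\leq z\leq1 .\]
Let $y$ solve $Py=-Pu_0$ as in Lemma \ref{inverse}, and put $u=u_0+y$. Then $r^+=e^{-\tau z}(y(z)-U^+(-z))$ has the stated bound. Also
\[u'(0)=2B^+(0)KE_\tau(0)f+2(B^+)'(0)E_\tau(0)f+y'(0)=2\tau B^+(0)E_\tau(0)f+O(1).\]

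For $v$ start from $v_0(z)=U^-(z)-U^-(2-z)$. The same calculation gives $\|Pv_0(z)\|\leq Ce^{-\tau z}=Ce^{-\tau}e^{\tau(1-z)}$. Lemma \ref{inverse}, used in the variable $1-z$, provides a correction $y$ with $y(1)=0$ and $\tau\|y(z)\|_\tau+\|y'(z)\|\leq Ce^{-\tau z}$. Since $v_0'(1)=2(U^-)'(1)$, the assertions about $v=v_0+y$ follow. \hfill$\square$

\section*{PART II - The Cross-Section and the Magnetic Potential}

\section{Reduction to a Boundary Identity}
We first bring each triple to the form \eqref{normal}. Set
\[\chi_j(z,x)=\int_0^zA_j(\partial_z)(s,x)\,ds,\qquad a_j=A_j-d\chi_j .\]
The form $a_j$ has no $dz$ component, and $a_j'=\iota_{\partial_z}dA_j$. Let $P_j=-\partial_z^2+L_j(z)$ be the operator \eqref{normal} built from $g_j,a_j$ and the effective potential $Q_j$. The conformal and gauge transformation laws give
\begin{equation}\label{conj}
H_j\big(c_j^{-1}e^{-i\chi_j}u\big)=c_j^{-\frac{n+2}{n-2}}e^{-i\chi_j}P_ju .
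\end{equation}
On $\Gamma_0$ we have $\partial_\nu(\cdot)\,dS_{G_j}=-c_j^2\,\partial_z(\cdot)\,dV_{g_j}$. Therefore
\begin{equation}\label{data}
\cC_j=\big\{\big((c_j^{-1}e^{-i\chi_j}u)(1),\ -c_j(0)u'(0)\,dV_{g_j}\big):u\in H^1(M),\ P_ju=0,\ u(0)=0\big\}.
\end{equation}
Define two smooth functions on $N$ by
\[\alpha=\frac{c_1(0)\,dV_{g_1}}{c_2(0)\,dV_{g_2}}>0,\qquad \beta=e^{i(\chi_2-\chi_1)(1)}\,\frac{c_2(1)}{c_1(1)} .\]

\begin{lemma}\label{identity}
Suppose that $\cC_1=\cC_2$. If $u,v\in\cX$ satisfy $P_1u=0$, $u(0)=0$, $P_2v=0$ and $v(1)=0$, then in $L^2(N,g_2)$
\begin{equation}\label{main}
(\beta u(1),v'(1))+(\alpha u'(0),v(0))=0 .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{data} there is $\tilde u\in H^1(M)$ with $P_2\tilde u=0$, $\tilde u(0)=0$, $\tilde u(1)=\beta u(1)$ and $\tilde u'(0)=\alpha u'(0)$. The equation gives $\tilde u''\in L^2((0,1);H^{-1}(N))$, so $\tilde u\in C^1([0,1];H^{-1}(N))$. By elliptic regularity, $\tilde u$ is smooth for $0\leq z<1$ and $v$ is smooth for $0<z\leq1$. Since $L_2(z)$ is symmetric, the Wronskian $(\tilde u,v')-(\tilde u',v)$ is constant on $(0,1)$. Its limits at the two ends give \eqref{main}.
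\end{proof}

\section{Proof of Theorem \ref{thm1}}
We insert in \eqref{main} the solution $u$ of Proposition \ref{cgo} for $P_1$ and the solution $v$ for $P_2$. Objects attached to $P_j$ carry the index $j$.

\subsection{The Metric of the Cross-Section}
Suppose that $|\xi_0|_{g_2}>|\xi_0|_{g_1}$ for some covector $\xi_0$ at a point $x_0$. For small $\epsilon>0$ let
\[I_j=\big\{\tau\in\R:\big|\tau-|\xi_0|_{g_j}/\epsilon\big|\leq\epsilon^{-3/4}\big\}.\]
Construct $u$ with a parameter $\tau_1\in I_1$ and $v$ with a parameter $\tau_2\in I_2$. The first term of \eqref{main} is $O(\tau_2e^{\tau_1-\tau_2})$, which is exponentially small in $1/\epsilon$. Dividing by $2\tau_1$, we get for all $f,\tilde f\in L^2(N)$
\begin{equation}\label{two}
|(TE_{1,\tau_1}(0)f,E_{2,\tau_2}(0)\tilde f)|\leq C\epsilon\|f\|\|\tilde f\|,\qquad T=B_2^-(0)^*\alpha B_1^+(0).
\end{equation}
The operator $T\in\Psi^0$ has a nowhere vanishing principal symbol.

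Let $f_\epsilon$ be the coherent state at $(x_0,\xi_0)$ and put $\Pi_j=\sqrt{2/\pi}\int_{I_j}E_{j,\tau}(0)^2d\tau$. This is a function of $K_j$ with values in $[0,1]$, and it tends to $1$ uniformly on the middle half of $I_j$. By \eqref{coherent}, the spectral component of $f_\epsilon$ outside that middle half has norm $O(\epsilon^{1/4})$. So $\Pi_jf_\epsilon-f_\epsilon\to0$, and $(T\Pi_1f_\epsilon,\Pi_2f_\epsilon)$ has a nonzero limit. On the other hand, \eqref{two}, \eqref{window} and the Cauchy--Schwarz inequality give
\[|(T\Pi_1f_\epsilon,\Pi_2f_\epsilon)|\leq C\epsilon\prod_{j=1}^2\int_{I_j}\|E_{j,\tau}(0)f_\epsilon\|\,d\tau\leq C\epsilon^{1/4}.\]
This contradiction shows that $|\xi|_{g_2}\leq|\xi|_{g_1}$ everywhere. Exchanging the triples gives $g_1=g_2$. We write $g$ for the common metric.

\subsection{The Magnetic Potential}
Now assume (H), and use the same parameter $\tau$ in both solutions. After division by $2\tau$, \eqref{main} reads
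\[\|E_\tau(0)T_0E_\tau(0)-E_\tau(-1)T_1E_\tau(1)\|=O(\tau^{-1}),\]
where $T_0=B_2^-(0)^*\alpha B_1^+(0)$ and $T_1=B_2^-(1)^*\beta B_1^+(1)$. Proposition \ref{symbol} gives $F\in C^\infty([0,1]\times SN)$ with
\[DF=0,\qquad F(0)=\alpha e^{(\psi_1-\psi_2)(0)},\qquad F(1)=\beta e^{(\psi_1-\psi_2)(1)} .\]
Exchanging the triples gives a solution $\tilde F$ with the reciprocal boundary values. By \eqref{reflection}, $F\tilde F=1$. Thus $U=Fe^{\psi_2-\psi_1}$ has no zeros, and
\[DU=(a_2-a_1)U,\qquad U(0)=\alpha,\qquad U(1)=\beta .\]
The smooth function $w=\log\alpha+\int_0^zU^{-1}\partial_zU$ satisfies $e^w=U$ and $Dw=a_2-a_1$. It is basic at $z=0$. It is also basic at $z=1$, because $e^{w(1)}=\beta$ and the fibres of $SN$ are connected. Proposition \ref{rigid} applies; note that $a_1=a_2=0$ in the second alternative of (H). We obtain $\partial_zw=0$ and $i\,d_Nw=a_2-a_1$.

It follows that $w=\log\alpha$ is real. As $a_2-a_1$ is also real, both sides of the last equation vanish. Hence, for a constant $\kappa>0$,
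\begin{equation}\label{kappa}
a_1=a_2,\qquad\alpha=\beta=\kappa .
\end{equation}
This gives \eqref{gauge} with $\chi=\chi_2-\chi_1$. \hfill$\square$

\section*{PART III - The Electric Potential}

\section{Determination up to a Function of the Axial Variable}
In this section and the next we assume (H) and $\cC_1=\cC_2$. By \eqref{kappa} we may use the same $a$, $\psi$ and $B^\pm$ for both operators. Note that $\sigma((B^-)^*B^+)=1$. The identity \eqref{main} has become
\begin{equation}\label{main2}
(u(1),v'(1))+(u'(0),v(0))=0 .
\end{equation}
Below, $u$ and $v$ are the solutions of Proposition \ref{cgo} for $P_1$ and $P_2$ respectively, with the same $\tau$. All error terms are uniform for $\|f\|,\|\tilde f\|\leq1$.

The equations show that $u'',v''\in C([0,1];H^{-1}(N))$. For any $y\in\cX$ with $y''\in C([0,1];H^{-1}(N))$ and $y(0)=0$, two integrations by parts give
\begin{equation}\label{green}
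\int_0^1(P_2y,v)\,dz=(y(1),v'(1))+(y'(0),v(0)).
\end{equation}

\begin{lemma}\label{axial}
There is a real $V\in C^\infty([0,1])$ with $V(0)=V(1)=0$ and $Q_2-Q_1=V'(z)$.
\end{lemma}
\begin{proof}
Taking $y=u$ in \eqref{green} and using \eqref{main2} gives $\int_0^1((Q_2-Q_1)u,v)\,dz=0$. Since $\int_0^1\|r^\pm(z)\|\,dz=O(\tau^{-1})$, Proposition \ref{symbol} applies with $T(z)=B^-(z)^*(Q_2-Q_1)B^+(z)$ and $T_0=T_1=0$. We get $w$ with $Dw=Q_2-Q_1$ and $w(0)=w(1)=0$. By Proposition \ref{rigid}, $w$ is basic, $d_Nw=0$ and $\partial_zw=Q_2-Q_1$. Take $V=w$.
\end{proof}

\section{Separation of Variables}
The goal of this section is to complete the proof of Theorem \ref{thm2}. The information we need lies two orders in $\tau^{-1}$ below the leading term used in Lemma \ref{axial}. A transformation operator lets us reach it without improving the CGO solutions.

\subsection{Transformation Operators}
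The following lemma is classical \cite{Ma}. We recall the proof for the sake of the smoothness statement.

\begin{lemma}\label{transform}
Let $b_1,b_2\in C^\infty([0,1])$ be real. There is a real smooth function $k$ on $\{0\leq s\leq z\leq1\}$ with $k(z,z)=\frac12\int_0^z(b_2-b_1)$ such that the operator
\[Wy(z)=y(z)+\int_0^zk(z,s)y(s)\,ds\]
satisfies $(-\partial_z^2+b_2)Wy=W(-\partial_z^2+b_1)y$ for every $C^2$ function $y$ with values in a Hilbert space and $y(0)=0$. For such $y$, $(Wy)(0)=0$ and $(Wy)'(0)=y'(0)$.
\end{lemma}
\begin{proof}
On the triangle $0\leq\eta\leq\xi$, $\xi+\eta\leq1$, solve the Volterra equation
\[\tilde k(\xi,\eta)=\frac12\int_\eta^\xi(b_2-b_1)+\int_\eta^\xi\int_0^\eta\big(b_2(t+t')-b_1(t-t')\big)\tilde k(t,t')\,dt'\,dt\]
by successive approximation. The right side gains one derivative, so $\tilde k$ is smooth. The function $k(z,s)=\tilde k(\frac{z+s}2,\frac{z-s}2)$ has the stated diagonal values, vanishes for $s=0$, and satisfies $k_{zz}-k_{ss}=(b_2(z)-b_1(s))k$. Integrating by parts twice,
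\[(Wy)''-W(y'')=2\Big(\frac d{dz}k(z,z)\Big)y+\int_0^z(k_{zz}-k_{ss})y\,ds=b_2Wy-W(b_1y).\]
The values at $z=0$ are immediate.
\end{proof}

We will meet integrals whose kernels vanish on the diagonal. Their leading terms are given by the next lemma.

\begin{lemma}\label{laplace}
Let $m\in\{1,2\}$.

\noindent{\rm (i)} Let $Z(z,s)$, $0\leq s\leq z\leq1$, be a smooth family of differential operators on $N$ of order $j\in\{0,1\}$. There is a smooth family $T(z)\in\Psi^0$, independent of $\tau,f,\tilde f$, such that
\[\tau^{m+1-j}\int_0^1\!\!\int_0^z(z-s)^m(Z(z,s)u(s),v(z))\,ds\,dz=\int_0^1(E_\tau(-z)T(z)E_\tau(z)f,\tilde f)\,dz+O(\tau^{-1}).\]
On $SN$, its symbol is $m!$ times the symbol of order $j$ of $Z(z,z)$.

\noindent{\rm (ii)} For $l\in C^\infty([0,1])$ there is $T_1\in\Psi^0$, independent of $\tau,f,\tilde f$, with $\sigma(T_1)=-2\,m!\,l(1)$ and
\[\tau^m\int_0^1(1-s)^ml(s)(u(s),v'(1))\,ds=(E_\tau(-1)T_1E_\tau(1)f,\tilde f)+O(\tau^{-1}).\]
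\end{lemma}
\begin{proof}
By \eqref{window}, $B^+(z)E_\tau(z)f$ and its derivative in $z$ are bounded in $\|\cdot\|_\tau$. Hence, in that norm,
\begin{equation}\label{freeze}
e^{-\tau s}u(s)=B^+(z)E_\tau(z)f+O\big(z-s+\tau^{-1}+e^{-2\tau s}\big).
\end{equation}
Also $\|\tau^{-j}Z(z,s)y\|\leq C\|y\|_\tau$, and $\tau^{-j}(1+K)^jE_\tau(z)=E_\tau(z)+O(\tau^{-1})$ in operator norm. Put
\[T(z)=m!\,B^-(z)^*Z(z,z)B^+(z)(1+K)^{-j}.\]
This operator has the stated symbol, and
\begin{align*}
\tau^{-j}e^{\tau(z-s)}(Z(z,s)u(s),v(z))&=\frac1{m!}(E_\tau(-z)T(z)E_\tau(z)f,\tilde f)\\
&\qquad+O\big(z-s+\tau^{-1}+e^{-2\tau s}+e^{-2\tau(1-z)}\big).
\end{align*}
Integrate this against $\tau^{m+1}(z-s)^me^{-\tau(z-s)}$. The integral of this weight in either variable is at most $m!$, and its integral over $0<s<z$ is $m!+O(e^{-\tau z/2})$. An extra factor $z-s$ costs $O(\tau^{-1})$. So every error contributes $O(\tau^{-1})$, which proves (i).

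For (ii), use \eqref{freeze} with $z=1$ and the formula for $v'(1)$. The same integration gives the claim with $T_1=-2\,m!\,l(1)B^-(1)^*B^+(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Apply Lemma \ref{transform} with $b_1=0$ and $b_2=V'$, so that $k(z,z)=V(z)/2$. Since $P_2=-\partial_z^2+V'+L_1(z)$ and $u''=L_1u$,
\[P_2Wu(z)=L_1(z)Wu(z)-W(L_1u)(z)=\int_0^zk(z,s)\big(L_1(z)-L_1(s)\big)u(s)\,ds .\]
Take $y=Wu$ in \eqref{green} and subtract \eqref{main2}. This gives the exact identity
\begin{equation}\label{exact}
\int_0^1\!\!\int_0^zk(z,s)\big((L_1(z)-L_1(s))u(s),v(z)\big)\,ds\,dz=\int_0^1k(1,s)(u(s),v'(1))\,ds .
\end{equation}
Let $\ell=i\,d_N^*a+|a|^2+Q_1$, as in \eqref{normal}. Since $k(1,1)=V(1)/2=0$, Taylor's formula gives a smooth family of 1-forms $\omega(z,s)$, a smooth family of functions $F(z,s)$ on $N$ and a smooth scalar function $l$ with
\begin{gather*}
k(z,s)\big(a(z)-a(s)\big)=(z-s)\omega(z,s),\qquad k(z,s)\big(\ell(z)-\ell(s)\big)=(z-s)F(z,s),\\
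k(1,s)=(1-s)l(s).
\end{gather*}
The operator on the left of \eqref{exact} is then $(z-s)\big(-2i\langle\omega,d_N\,\cdot\,\rangle+F\big)$, and
\[\omega(z,z)=\tfrac12Va',\qquad F(z,z)=\tfrac12V\ell' .\]

\emph{First order.} Multiply \eqref{exact} by $\tau$ and use Lemma \ref{laplace} with $m=1$. The term containing $F$ is $O(\tau^{-1})$, and the symbol of $-2i\langle\omega,d_N\,\cdot\,\rangle$ is $2\omega$. Proposition \ref{symbol} gives a smooth $w$ with
\[Dw=Va',\qquad w(0)=0,\qquad w(1)=-2l(1).\]
By Proposition \ref{rigid}, $\partial_zw=0$, and so $w=0$. Thus
\begin{equation}\label{first}
Va'=0,\qquad l(1)=0 .
\end{equation}

\emph{Second order.} By \eqref{first} we can write $\omega(z,s)=(z-s)\tilde\omega(z,s)$ and $l(s)=(1-s)\tilde l(s)$ with $\tilde\omega,\tilde l$ smooth. Also $F(z,z)=\frac12V\partial_zQ_1$. Now multiply \eqref{exact} by $\tau^2$. Use Lemma \ref{laplace} with $m=2$ for the terms containing $\tilde\omega$ and $\tilde l$, and with $m=1$, $j=0$ for the term containing $F$. Proposition \ref{symbol} gives a new $w$ with
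\[Dw=\tfrac12V\partial_zQ_1+4\tilde\omega(z,z),\qquad w(0)=0,\qquad w(1)=-4\tilde l(1).\]
In the second alternative of (H), all the 1-forms above are zero. So Proposition \ref{rigid} applies in both cases: $w$ is basic, and
\[\partial_zw=\tfrac12V\partial_zQ_1,\qquad i\,d_Nw=4\tilde\omega(z,z).\]

Let $I$ be an open interval on which $V$ has no zero. By \eqref{first}, $a$ is independent of $z$ on $I$. Hence $\tilde\omega(z,z)=0$ and $d_Nw=0$ there. Differentiating in $z$ gives $d_N\partial_zQ_1=0$ on $I\times N$, that is, $Q_1=p(x)+b(z)$. Since $a'=\iota_{\partial_z}dA_j$ and $Q_2=Q_1+V'$, both triples separate on $I$. \hfill$\square$

\section{Description of the Triples With Equal Data}
It remains to identify the ambiguity in the separable case and to check that our necessary conditions are sufficient.

\subsection{Proof of Theorem \ref{thm3}}
Note first that \eqref{gauge} implies \eqref{kappa}. Indeed $\chi$ is a constant multiple of $2\pi$ on $\Gamma_0$, and $\chi_2-\chi_1=\chi-\chi(0)$.

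(i) Suppose that $\cC_1=\cC_2$. Theorem \ref{thm1} gives \eqref{gauge}. If the first triple separates on no interval, Theorem \ref{thm2} gives $V=0$. If $Q_1=Q_2$ along a curve joining the ends, then $V'=0$, because the curve meets every slice. In both cases $Q_1=Q_2$. Conversely, \eqref{gauge} and $Q_1=Q_2$ give $P_1=P_2$. The correspondence $u\mapsto\kappa u$ in \eqref{data} then shows that $\cC_1=\cC_2$.

(ii) Here $a_1$ is independent of $z$. Put $L_0=d_{a_1}^*d_{a_1}+p$. Let $S_j(z,\mu)$ be the solution of
\[-S_j''+(b_j+\mu)S_j=0,\qquad S_j(0,\mu)=0,\qquad S_j'(0,\mu)=1 .\]
We use the following standard facts \cite{Ma}. The function $S_j(1,\cdot)$ is entire, and $|S_j(1,\varrho^2)|\leq Ce^{|\operatorname{Re}\varrho|}$. It satisfies $S_j(1,\varrho^2)\sim e^\varrho/(2\varrho)$ as $\varrho\to+\infty$. Its zeros are simple and are the negatives of the Dirichlet eigenvalues of $-\partial_z^2+b_j$. By Hadamard's factorization theorem, the two Dirichlet spectra agree exactly when $S_1(1,\cdot)=S_2(1,\cdot)$.

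Suppose that $\cC_1=\cC_2$. Theorems \ref{thm1} and \ref{thm2} give \eqref{gauge} and $Q_2=p+b_2$ with $b_2=b_1+V'$. Let $L_0e=\mu e$ with $\|e\|=1$. In \eqref{main2}, which holds for all solutions as in Lemma \ref{identity}, take $u=S_1(z,\mu)e$ and $v=y(z)e$, where
\[-y''+(b_2+\mu)y=0,\qquad y(1)=0,\qquad y'(1)=-1 .\]
We get $S_1(1,\mu)=y(0)$. The constancy of the Wronskian of $y$ and $S_2$ gives $y(0)=S_2(1,\mu)$. Thus the function
\[\varrho\mapsto e^{-\varrho}\big(S_1(1,\varrho^2)-S_2(1,\varrho^2)\big),\]
which is bounded and holomorphic in $\operatorname{Re}\varrho>0$, vanishes whenever $\varrho^2$ is an eigenvalue of $L_0$.

Choose a real smooth $\phi$ with $|d_N\phi|=1$ on a small ball, and a nonzero cutoff $\eta$ supported in that ball. Then $\|(L_0-\varrho^2)(e^{i\varrho\phi}\eta)\|\leq C\varrho$ for $\varrho\geq1$. As $L_0$ is self-adjoint, every large real $\varrho$ lies within a bounded distance of the square root of an eigenvalue. These zeros violate the Blaschke condition in the half plane. Hence $S_1(1,\cdot)=S_2(1,\cdot)$.

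The converse is the mechanism found in \cite{DKN1,DKN2}; we verify it in our setting. Assume \eqref{gauge} and $S_1(1,\cdot)=S_2(1,\cdot)$. Let $W$ be the operator of Lemma \ref{transform} for $b_1,b_2$. Since $WS_1=S_2$, we have $\int_0^1k(1,s)S_1(s,\mu)\,ds=0$ for all $\mu$. The Dirichlet eigenfunctions are complete, so $k(1,\cdot)=0$.

Let $u\in H^1(M)$ solve $P_1u=0$ with $u(0)=0$; it is smooth for $z<1$. Since $W$ commutes with $L_0$, the function $\tilde u=\kappa Wu\in H^1(M)$ satisfies
\[P_2\tilde u=0,\qquad\tilde u(0)=0,\qquad\tilde u'(0)=\kappa u'(0),\qquad\tilde u(1)=\kappa u(1).\]
By \eqref{data} and \eqref{kappa}, $\cC_1\subset\cC_2$. The other inclusion follows by symmetry.

Finally, suppose that $Q_1$ and $\iota_{\partial_z}dA_1$ are analytic in $z$. If the first triple separates on some interval, then $\iota_{\partial_z}dA_1$ and $\partial_z(Q_1(z,x)-Q_1(z,x'))$ vanish on that interval for all $x,x'$. By analyticity they vanish on $(0,1)$, and we are in case (ii). Otherwise we are in case (i). \hfill$\square$

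\subsection{Proof of Corollary \ref{cor}}
The relation $G_2=h^{4/(n-2)}G_1$ means that $g_1=g_2$ and $h=c_2/c_1$. Assume this, and put $m=\frac{n+2}{n-2}$. By \eqref{conj},
\[P_2c_2=-\lambda c_2^m,\qquad P_1c_2=c_1^m(-\Delta_{G_1}-\lambda)h .\]
Subtracting, we find
\[(Q_2-Q_1)c_2=c_1^m\big(\Delta_{G_1}h+\lambda(h-h^m)\big).\]
So \eqref{gauge} together with $Q_1=Q_2$ is equivalent to $G_2=h^{4/(n-2)}G_1$ together with \eqref{yamabe}. Theorem \ref{thm3}(i) gives the stated equivalence.

If the metrics agree at a boundary point, then $\kappa=1$. For $\lambda=0$, $h$ is harmonic and equals $1$ on $\partial M$, so $h=1$. For $\lambda>0$, the equation rules out an interior maximum larger than $1$ and an interior minimum smaller than $1$, so again $h=1$.

For the genericity statement, fix an interval $I$ with rational endpoints. The set of $c$ for which the triple separates on $I$ is closed in the $C^\infty$ topology. Let $c$ belong to it. Choose $\eta$ supported in a small ball in $I\times N$, with $\eta=0$ and $(\partial_z^2+\Delta_g)\eta\neq0$ at the centre. For small $t\neq0$, replacing $c$ by $c+t\eta$ changes $Q$ by a nonzero function supported in that ball. Such a function is not of the form $p(x)+b(z)$ on $I\times N$. The set is therefore nowhere dense, and Baire's theorem completes the proof. \hfill$\square$

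\begin{thebibliography}{99}

\bibitem{BU} A. Bukhgeim and G. Uhlmann, Recovering a potential from partial Cauchy data, Comm. Partial Differential Equations 27 (2002), 653--668.

\bibitem{CFKU} C. I. C\^arstea, A. Feizmohammadi, K. Krupchyk and G. Uhlmann, The anisotropic Calder\'on problem and its linearizations from local boundary measurements, arXiv:2612.32591.

\bibitem{DS} N. S. Dairbekov and V. A. Sharafutdinov, Some problems of integral geometry on Anosov manifolds, Ergodic Theory Dynam. Systems 23 (2003), 59--74.

\bibitem{DKN1} T. Daud\'e, N. Kamran and F. Nicoleau, Non-uniqueness results for the anisotropic Calder\'on problem with data measured on disjoint sets, Ann. Inst. Fourier 69 (2019), 119--170.

\bibitem{DKN2} T. Daud\'e, N. Kamran and F. Nicoleau, On the hidden mechanism behind non-uniqueness for the anisotropic Calder\'on problem with data on disjoint sets, Ann. Henri Poincar\'e 20 (2019), 859--887.

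\bibitem{DKN3} T. Daud\'e, N. Kamran and F. Nicoleau, A survey of non-uniqueness results for the anisotropic Calder\'on problem with disjoint data, arXiv:1803.00910.

\bibitem{DKSaU} D. Dos Santos Ferreira, C. Kenig, M. Salo and G. Uhlmann, Limiting Carleman weights and anisotropic inverse problems, Invent. Math. 178 (2009), 119--171.

\bibitem{DKSjU} D. Dos Santos Ferreira, C. Kenig, J. Sj\"ostrand and G. Uhlmann, Determining a magnetic Schr\"odinger operator from partial Cauchy data, Comm. Math. Phys. 271 (2007), 467--488.

\bibitem{DKLS} D. Dos Santos Ferreira, Y. Kurylev, M. Lassas and M. Salo, The Calder\'on problem in transversally anisotropic geometries, J. Eur. Math. Soc. 18 (2016), 2579--2626.

\bibitem{IUY} O. Imanuvilov, G. Uhlmann and M. Yamamoto, Inverse boundary value problem by measuring Dirichlet data and Neumann data on disjoint sets, Inverse Problems 27 (2011), 085007.

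\bibitem{KS} C. Kenig and M. Salo, The Calder\'on problem with partial data on manifolds and applications, Anal. PDE 6 (2013), 2003--2048.

\bibitem{KSaU} C. Kenig, M. Salo and G. Uhlmann, Inverse problems for the anisotropic Maxwell equations, Duke Math. J. 157 (2011), 369--419.

\bibitem{KSU} C. Kenig, J. Sj\"ostrand and G. Uhlmann, The Calder\'on problem with partial data, Ann. of Math. 165 (2007), 567--591.

\bibitem{KLU} K. Krupchyk, M. Lassas and G. Uhlmann, Inverse problems with partial data for a magnetic Schr\"odinger operator in an infinite slab and on a bounded domain, Comm. Math. Phys. 312 (2012), 87--126.

\bibitem{LO} M. Lassas and L. Oksanen, Inverse problem for the Riemannian wave equation with Dirichlet data and Neumann data on disjoint sets, Duke Math. J. 163 (2014), 1071--1103.

\bibitem{LU} X. Li and G. Uhlmann, Inverse problems with partial data in a slab, Inverse Probl. Imaging 4 (2010), 449--462.

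\bibitem{Ma} V. A. Marchenko, Sturm--Liouville Operators and Applications, Birkh\"auser, 1986.

\bibitem{NSU} G. Nakamura, Z. Sun and G. Uhlmann, Global identifiability for an inverse problem for the Schr\"odinger equation in a magnetic field, Math. Ann. 303 (1995), 377--388.

\bibitem{OA} OpenAI, Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch, preprint (2026), github.com/openai/math.

\bibitem{PSU} G. P. Paternain, M. Salo and G. Uhlmann, Invariant distributions, Beurling transforms and tensor tomography in higher dimensions, Math. Ann. 363 (2015), 305--362.

\bibitem{SU} J. Sylvester and G. Uhlmann, A global uniqueness theorem for an inverse boundary value problem, Ann. of Math. 125 (1987), 153--169.

\bibitem{Ta} M. E. Taylor, Pseudodifferential Operators, Princeton University Press, 1981.

\end{thebibliography}

\end{document}
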